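# The Sard conjecture fails for generic distributions and for Carnot groups of step three

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every rank $m\ge2$ and every sufficiently large dimension, the singular curves issuing from a given point fill an open set, for an open and dense set of distributions. The same holds for generic control-affine systems in fixed time. We also construct a Carnot group of step three in which almost every point is a critical value of the endpoint map. This disproves the generic, real-analytic and Carnot group versions of the sub-Riemannian Sard conjecture.

## 1. Introduction

Let $\Delta$ be a smooth distribution of rank $m$ on an $n$-manifold $M$, and let $o\in M$. A horizontal curve from $o$ is *singular* if it is a critical point of the endpoint map. Let $\mathrm{Abn}(o)$ be the set of endpoints of such curves. The Sard conjecture of Zhitomirskii and Montgomery [M, §10.2] asserts that $\mathrm{Abn}(o)$ has measure zero when $\Delta$ is bracket-generating.

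**Previous results.** Chitour, Jean and Trélat [CJT1, CJT2] proved that, for generic distributions and control-affine systems, all nontrivial singular trajectories have minimal order and corank one. Belotto da Silva, Parusiński and Rifford [BPR] proved the conjecture for generic distributions with $n=m+1$. A strong form holds for analytic distributions in dimension three [BFPR]. The conjecture also holds for Carnot groups of step two [AGL, LMOPV], for those of rank three and step three [BV], and for rank-two metabelian groups [LLNPR].

In September 2026, Lerario, Rizzi and Tiberio [LRT] found a $C^\infty$ counterexample, and Wang and Zelenko [WZ] then found an equiregular one. Both use infinitely many bump functions. Both have nontrivial singular curves of corank at least two, so they are not generic. The analytic and Carnot group cases are explicitly left open in [LRT].

**New results.** Spaces of distributions and vector fields carry the Whitney $C^\infty$ topology.

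**Theorem A.** *For every $m\ge2$ there is $n_0(m)$ with the following property. If $\dim M\ge n_0(m)$ and $o\in M$, then $\mathrm{Abn}(o)$ has nonempty interior for an open and dense set of rank-$m$ distributions on $M$. This set is defined by a coordinate-invariant condition on a finite jet at $o$.*

In particular, there are polynomial, equiregular counterexamples of every rank $m\ge2$, and they survive all small perturbations. By Baire's theorem, a generic distribution in these dimensions violates the conjecture at an open dense set of base points.

**Theorem B.** *Let $m\ge 2$, $\dim M\ge n_0(m)$ and $o\in M$. For an open and dense set of tuples $(f_0,\dots,f_{m-1})$ and all sufficiently small $T>0$, the critical values of the time-$T$ endpoint map of*
$$\dot x=f_0(x)+\sum_{i=1}^{m-1}u_if_i(x),\qquad x(0)=o,\quad u\in L^\infty([0,T],\mathbb R^{m-1}),$$
*form a set with nonempty interior.*

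**Theorem C.** *There is a Carnot group of step $3$, rank $27$ and dimension $339$ in which the set $\mathrm{Abn}$ of the identity contains an open set of full Haar measure.*

The step in Theorem C is optimal. The dimensions are not optimized, and $n_0(m)$ is very large. We make no claim about the *minimizing* Sard conjecture.

**Method.** As in [K1, LRT], an open set of critical values arises from infinitely many discrete choices. In Theorem C, logarithmic spirals supply the choices. This proof is elementary and occupies §2.

In Theorems A and B, chaotic dynamics supplies them. We blow up a degenerate covector of finite codimension and find a transverse homoclinic orbit. The times at which an extremal follows this orbit then act as controls. The use of such covectors follows Kupka's work on Fuller's phenomenon [K2]; see [ZLH] for chaos in that setting. The steering argument is inspired by blenders [BD] and scattering maps [GLS].

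## 2. Proof of Theorem C

### The group

Use coordinates $(x_j,y_j,p_j)$, $1\le j\le9$, on $\mathbb R^{27}$. Put $x=(x_1,\dots,x_9)$, $w_j=(x_j,y_j)$, $\partial_j=\partial_{x_j}$ and
$$\beta_j=(x_j-y_j)\,dx_j+(x_j+y_j)\,dy_j .$$
Let $\theta_1,\dots,\theta_{312}$ be the following homogeneous 1-forms:

- the 36 forms $x_jdy_j,\ p_jdx_j,\ p_jdy_j,\ p_j\beta_j$;
- primitives, in the variables $x$, of a basis of the constant 2-forms (36 forms) and of the closed 2-forms with linear coefficients (240 forms).

The integrals of the last 276 forms along a path are its *$x$-moments*. The $d\theta_a$ are linearly independent, and their span is invariant under translations.

The distribution $dz_a=\theta_a$ on $\mathbb R^{27}\times\mathbb R^{312}$ is spanned by the fields $X_e=e+\sum\theta_a(e)\partial_{z_a}$, $e\in\mathbb R^{27}$. We have $[X_e,X_{e'}]=\sum d\theta_a(e,e')\partial_{z_a}$, and further brackets differentiate these coefficients. So the $X_e$ generate a transitive stratified Lie algebra of step three.

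A combination of the $[X_e,X_{e'}]$ that vanishes at the origin annihilates the constant forms $d\theta_a$, hence also the derivatives of the linear ones. It therefore vanishes identically. Thus the algebra has dimension 339, and our distribution is that of a Carnot group $\mathbb G$.

A Lipschitz path in $\mathbb R^{27}$ *represents* a point of $\mathbb G$: translate it to start at $0$, lift it, and take the endpoint. Paths with the same endpoints and the same integrals $\int\theta_a$ represent the same point.

Call a path *characteristic* for $\omega=d\theta$, where $0\ne\theta\in\operatorname{span}(\theta_a)$, if $\iota_{\dot\gamma}\omega=0$ almost everywhere. For variations fixing the initial point we then have $\delta\int_\gamma\theta=\theta(\delta\gamma(1))$. Together with translation invariance, this shows that a characteristic path represents a critical value.

We use forms
$$\omega=\sum_j\lambda_j\,d(p_j\beta_j)+\omega',$$
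where all $\lambda_j\ne0$ and $\omega'$ is a closed 2-form in $x$ with linear coefficients.

Drop the index $j$, put $S=x\partial_x+y\partial_y-2p\partial_p$, and write $\equiv$ for equality modulo exact forms. The contractions of $d(p\beta)$ with five vector fields are
$$
\begin{array}{c|c|c|c|c}
\partial_p&p\partial_p&\partial_y&\partial_x&S\\ \hline
\beta\equiv2x\,dy&p\beta&-(x+y)dp-2p\,dx\equiv p(dy-dx)&\equiv p(dx+dy)&-d(p|w|^2)
\end{array}\tag{1}
$$

### Step 1: choosing a translate

Let $\gamma_0$ represent $g\in\mathbb G$. For each $j$, assume that $\int dx\ne0$ and $\int dx\int p\,dy\ne\int dy\int p\,dx$.

There is then a unique translation in $w$ making $\int\beta=\int p\beta=0$. After that, a unique translation in $p$ makes the integral of the third form in (1) vanish, and it preserves the first two equations. Replace $\gamma_0$ by this translate, and let $s_j$ be the integral of the fourth form.

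The endpoints of $(w_j,p_j)$ and the number $s_j$ are rational functions of the seven coordinates of $g$ with index $j$. By (1), they determine these seven coordinates. Hence, for $g$ in a nonempty Zariski open set, all $s_j\ne0$ and $x_j+y_j\ne0$ at both endpoints. Assume this.

The leaves of $\beta=0$ are the spirals $r=r_0e^{-\vartheta}$. Their points on the line $x+y=0$ are their *turning points*. Successive turning points differ by the factor $\varrho=-e^{-\pi}$, and $x$ is strictly monotone between them.

From the initial value of $w_j$, follow its leaf to an adjacent turning point, choosing the direction in which $x_j$ changes by $v_j>0$. Do the same from the final value, with change $v'_j>0$ for $j\le4$ and $v_j'<0$ for $j\ge5$.

Any eight of the vectors $(v_j,v'_j)$ span $\mathbb R^2$. Thus the plane $L=\operatorname{span}(v,v')\subset\mathbb R^9$ contains no $\partial_j$. We can therefore choose all $\lambda_j\neq0$ so that $(\lambda_js_j)_j$ annihilates $L$.

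### Step 2: choosing $\omega'$

Let $U$ be the 7-dimensional space of linear functions vanishing on $L$. Let $\Omega$ be the space of closed 2-forms with linear coefficients in the variables $U$.

If $Y\notin L$ is a constant field, the Lie derivative $\mathcal L_Y$ has rank $\binom72=21$ on $\Omega$. We claim that if $D=\sum\alpha_jx_j\partial_j\ne0$, then $\mathcal L_D$ has rank at least $25$ on $\Omega$.

Indeed, $DU\ne0$ because $L$ contains no $\partial_j$. If $D$ acts on $U$ as a scalar, then $\mathcal L_D$ is injective. Otherwise choose $u\in U$ and a vector $e$ with $u(e)=0$ and $(Du)(e)=1$. The space $U_0=\{u'\in U:u'(e)=(Du')(e)=0\}$ has dimension at least 5. Every 1-form $\eta$ with linear coefficients in the variables $U_0$ satisfies $\iota_e\mathcal L_Dd(u\eta)=\eta$. This proves the claim.

Let $\mathcal Y=\operatorname{span}(\partial_j,x_j\partial_j)/L$, which has dimension 16. Consider the map
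$$\Omega\to\mathcal Y^*,\qquad \omega'\mapsto\Big(Y\mapsto\int_{\gamma_0}\iota_Y\omega'\Big).\tag{2}$$
Fix the 63 coordinates of $g$ used in Step 1 and vary the $x$-moments. Since $d\iota_Y\omega'=\mathcal L_Y\omega'$, a given $Y\ne0$ annihilates the image of (2) only on a set of codimension at least 21. As $\dim\mathbb P\mathcal Y=15$, the map (2) is onto for almost all $x$-moments. By continuity and Fubini's theorem, it is onto for $g$ in an open set of full measure. Fix such a $g$.

By the choice of the $\lambda_j$, the equations
$$\int_{\gamma_0}\iota_Y\omega=0\qquad\text{for all 45 fields $Y$ in (1)}\tag{3}$$
define a nonempty affine subspace of $\Omega$ of codimension 16. The forms killed by some $\mathcal L_D$ with $D\neq0$ make up a set of codimension at least $25-8=17$. So we can choose $\omega'$ satisfying (3) such that the nine forms $x_j\iota_{\partial_j}\omega'$ are independent modulo exact forms.

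### Step 3: characteristic paths to the origin

Where $w_j\ne0$, the fields $\partial_{p_j}$, $S_j$ and $(x_j+y_j)\partial_{x_j}-(x_j-y_j)\partial_{y_j}-2p_j\partial_{p_j}$ are independent. The last lies in the kernel of $d(p_j\beta_j)$. Contracting $\omega$ with them shows that a path is characteristic if, for every $j$,
$$\beta_j(\dot w_j)=0,\qquad (x_j+y_j)\,\omega'(\partial_j,\dot x)=0,\qquad \lambda_j\tfrac{d}{dt}(p_j|w_j|^2)=x_j\,\omega'(\partial_j,\dot x).\tag{4}$$

**Lemma 1.** *There is a characteristic path of finite length that starts with the initial values $w_j$ of $\gamma_0$, ends at the origin, and has arbitrarily prescribed $x$-moments. The same holds for the final values of the $w_j$.*

*Proof.* First move $x$ along the vector $v$ (or $v'$), keeping each $w_j$ on its leaf. Since $v\in\ker\omega'$, the first two equations in (4) hold. We arrive at a point $x=a$ where every $w_j$ is a turning point.

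Now use the grid $\prod_j\{\varrho^ka_j:k\ge0\}$. Along an edge, one $w_j$ follows its leaf between successive turning points while the others stay fixed. The first two equations in (4) hold again.

The $x$-moments of grid loops based at $a$ span $\mathbb R^{276}$. Indeed, suppose a closed affine 2-form has zero integral over all grid rectangles. Then each coefficient vanishes at the centres of the corresponding rectangles, so it vanishes identically.

Let $\Lambda$ be a lattice generated by the moments of 276 such loops. Scaling loops by $\varrho$ acts on moments by a diagonal matrix $E$ with entries $\varrho^2$ and $\varrho^3$. Every vector $\xi_0$ can be written as $\sum_{k\ge0}E^kl_k$ with $l_k\in\Lambda$ bounded: take $l_k$ nearest to $\xi_k$, and set $\xi_{k+1}=E^{-1}(\xi_k-l_k)$.

At stage $k$, traverse $\varrho^k$ times a loop with moments $l_k$, and then $\varrho^k$ times a fixed grid path from $a$ to $\varrho a$. Only finitely many different loops are needed. Choosing $\xi_0$ suitably gives the prescribed moments.

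Finally, define $\lambda_jp_j|w_j|^2$ to be minus the integral of $x_j\iota_{\partial_j}\omega'$ over the rest of the path. This gives the third equation in (4). During stage $k$ we have $|w_j|\asymp|\varrho|^k$, while this integral and its variation are $O(|\varrho|^{3k})$. Hence $p_j$ and its variation are $O(|\varrho|^k)$. The path has finite length and converges to the origin. ∎

### Step 4: conclusion

By the independence obtained in Step 2, we can choose the moments of the first path in Lemma 1 so that its initial values $p_j$ are those of $\gamma_0$. Let $\gamma$ be this path followed by the reverse of the second one. Choose the moments of the second so that $\gamma$ and $\gamma_0$ have the same $x$-moments.

The paths $\gamma$ and $\gamma_0$ have the same initial point and the same final $w_j$. Both satisfy (3), because $\gamma$ is characteristic. They give the same integrals to the forms $\iota_Y\omega'$, and hence to all the forms in (1).

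The fifth form shows that their final $p_j$ agree. The other four then show that all $\int\theta_a$ agree. So $\gamma$, parametrized with constant speed, is a characteristic path representing $g$. ∎

## 3. A chaotic Hamiltonian

The rest of the paper proves Theorems A and B. Its notation is independent of §2.

**Lemma 2.** *There is a polynomial $U(q_1,q_2)$ such that the zero level of*
$$\mathcal H=\tfrac12p_1^2+p_2q_1+U(q)$$
*contains:*

*(a) a hyperbolic periodic orbit $\Gamma$ with multipliers close to $e^{\pm\pi}$, along which $q$ runs round the unit circle at unit speed, and with $\oint_\Gamma p\,dq=0$;*

*(b) a homoclinic orbit $\Gamma'$ to $\Gamma$, transverse within the level, along which $|q|\not\equiv1$, and with action $\mathcal J\ne0$.*

Here $\mathcal J$ is the limit of $\int p\,dq$ over long arcs of $\Gamma'$ whose two ends tend to the same point of $\Gamma$.

*Proof.* Put $r=(|q|^2-1)/2$ and consider
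$$\tfrac12p_1^2+p_2q_1-p_1q_2-\tfrac12r^2(1-r)q_1^2+\varepsilon r^2U_1(q).$$
The circle $\Gamma=\{r=0,\ p=0\}$ is an orbit for every $\varepsilon$. For $\varepsilon=0$, the surface $p=\mu q$, $\mu^2=r^2(1-r)$ is invariant. On it,
$$r'=\mu q_1^2,\qquad \mu'=(r-\tfrac32r^2)q_1^2 .$$
For $0\le r\le1$, the polar angle of $q$ increases at rate at least $1/2$. Thus $\Gamma$ has multipliers $e^{\pm\pi}$, and the part $0<r\le 1$ is filled by a circle of homoclinic orbits. Each has action $\oint\mu\,dr=8/15$.

By the Poincaré–Melnikov theorem [GH, Ch. 4], a nondegenerate critical point of $\int r^2U_1\,d\tau$ on this circle of orbits gives a nearby transverse homoclinic orbit for small $\varepsilon\ne0$.

Over a point with $0<r<1$ and $q_1\ne0$ pass one outgoing and one incoming orbit. Their projections are transverse, so after moving the point slightly we may assume that these orbits are different. A smooth $U_1$ supported near that point can then produce any prescribed Melnikov integral near the outgoing orbit. Choose one with a nondegenerate critical point, and approximate $U_1$ in $C^2$ by a polynomial.

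Finally, the substitution $(p_1,p_2)\mapsto(p_1+q_2,p_2+q_1)$ gives the stated form of $\mathcal H$. It changes $p\,dq$ by an exact form. ∎

The orbit $\Gamma$ continues to orbits $\Gamma_E$ of energy $E$, with period $\Pi(E)$ and action $J(E)$. The classical identity $dJ/dE=\Pi$ gives
$$J(E)=\Pi(E)E+O(E^2).\tag{5}$$

A solution of the variational equation with $\delta q_2\equiv0$ vanishes identically. So at some point $O\in\Gamma$, the stable eigenvector has $\delta q_2\neq0$. The tangent space of $\bigcup_EW^s(\Gamma_E)$ is the symplectic orthogonal of that vector. Hence
$$\partial_{p_2}\text{ is transverse to }\textstyle\bigcup_EW^s(\Gamma_E)\text{ at }O.\tag{6}$$

## 4. A class of distributions and its blow-up

Write $m=2+2k$ or $m=3+2k$. Fix $N\ge9$ so large that $\hat U=t^{N-2}U(Q_1/t^5,Q_2/t^7)$ is a polynomial. On $\hat M=\mathbb R^{5+2k}$, with coordinates $(t,y,Q_1,Q_2,Z,\alpha_i,\beta_i)$, define the *model* distribution by
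$$dQ_2=-Q_1dt,\qquad dZ=-t^{N-8}y\,dQ_1-\big(\tfrac12t^{N-8}y^2+\hat U\big)dt-\sum_{i=1}^k\alpha_i\,d\beta_i,$$
together with $dQ_1=-y\,dt$ if $m$ is even.

The *base coordinates* $x_0=t,x_1,\dots,x_{m-1}$ are $t,y,\alpha_i,\beta_i$, and also $Q_1$ if $m$ is odd. Let $\hat X_i$ be the frame with $\hat X_ix_j=\delta_{ij}$. Its brackets yield $t^{N-8}\partial_Z$, then $\partial_Z$, $\partial_{Q_1}$ and $\partial_{Q_2}$. So the model is bracket-generating at $0$, of some step $s_0\ge2$.

Put $R=7N$. Extend $\hat M$ to $\mathbb R^n$ by coordinates $z_a$ with weights $d_a\in\{1,\dots,R\}$, to be specified in §8. Give the model coordinates weight 1. A function has *weight $\ge l$* if it lies in the ideal generated by the monomials of weight $\ge l$.

A *marked distribution* is a germ of $\Delta$ together with a section $\theta$ of $\Delta^*$ and a ray in $\Delta(o)$. The marking is needed only for Theorem B.

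Let $\mathcal A$ be the affine space of marked distributions at $o=0$ with arbitrary $\theta$, with ray $\mathbb R_+X_0(0)$, and with a frame $X_i=\hat X_i+\Xi_i$ such that:

- $\Xi_i$ annihilates the base coordinates;
- $\Xi_i$ applied to any other model coordinate has weight $\ge R$;
- $\Xi_iz_a$ has weight $\ge d_a-1$.

Fix $A\in\mathcal A$. Put $h_i=\langle\lambda,X_i\rangle$ and $h_{ij}=\langle\lambda,[X_i,X_j]\rangle$. Singular curves are the projections of the curves in $\Delta^\perp\setminus0$ that satisfy
$$\dot\lambda=\sum_i u_i\vec h_i,\qquad \sum_jh_{ij}u_j=0\tag{7}$$
(see [CJT2, §2.4]). We take $u_0=1$, so that time is $t$. We add a variable $T$ with $\dot T=\sum u_i\theta(X_i)$.

As fibre coordinates on $\Delta^\perp$, use the momenta $\zeta,P_2,\zeta_a$ of $Z,Q_2,z_a$, and the momentum $P_1$ of $Q_1$ if $m$ is even. Give $\zeta_a$ weight $R+1-d_a$ and the other momenta weight $0$.

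The *slow variables* $V_j$ and their exponents $e_j$ are:

- $z_a$, with exponent $d_a$;
- $\zeta_a$, with exponent $R+1-d_a$;
- $\alpha_i,\ \beta_i,\ Z,\ \zeta-1,\ T$, with exponent $1$.

Substitute
$$t=\rho^2,\quad y=t^3p_1,\quad Q_1=t^5q_1,\quad Q_2=t^7q_2,\quad P_2=\zeta t^{N-7}p_2,\quad V_j=\rho^{e_j}v_j .$$
A prime denotes $d/d\tau=-t^2\,d/dt$. In the next lemma, $O(\rho^l)$ means $\rho^l$ times a smooth function, for $(q,p,v)$ bounded and $\rho$ small.

**Lemma 3.** *There is a smooth system of the following form whose orbits in $\rho>0$ give solutions of (7):*
$$
\begin{aligned}
\rho'&=-\tfrac12\rho^3,\\
q'&=\mathcal H_p+t\,(5q_1,7q_2)+O(\rho^{3N}),\\
p'&=-\mathcal H_q+t\,((N-5)p_1,(N-7)p_2)+O(\rho^{3N}),\\
v_j'&=\tfrac12e_j\rho^2v_j+O(\rho^3).
\end{aligned}\tag{8}
$$
*Along it, $u_i=O(t)$ for $i\ge1$, and $Z'=t^N(\mathcal H-p\cdot\mathcal H_p)+O(\rho^{3N})$. Each Taylor coefficient of (8) in $\rho$ depends polynomially on a finite jet of $A$.*

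*Proof.* For the model, in both parities, $\zeta,\alpha,\beta$ are constant and
$$\dot Q_2=-Q_1,\quad\dot Q_1=-y,\quad \tfrac d{dt}(\zeta t^{N-8}y)=P_2+\zeta\hat U_{Q_1},\quad \dot P_2=\zeta\hat U_{Q_2},\quad \dot Z=\tfrac12t^{N-8}y^2-\hat U.$$
This gives the stated equations for $q,p,Z$ without error terms, and it gives $u_i=O(t)$.

In general, $\langle\lambda,\Xi_i\rangle$ has weight $\ge R$. Hence each $\vec h_i$ lowers weights by at most one, and $h_{ij}$ differs from its model value by a function of weight $\ge R-1$. After the substitution, a function of weight $\ge l$ is $O(\rho^l)$.

Suppose $m$ is odd. The model matrix $(h_{ij})_{i,j\ge1}$ consists of $2\times2$ blocks with entries $\pm\zeta t^{N-8}$ or $\pm\zeta$. The equations with $i\ge1$ therefore determine $u$, and $u$ differs from its model value by $O(\rho^{R-2N})$. The equation with $i=0$ follows by skew-symmetry.

Suppose $m$ is even. Use the invertible $(\alpha,\beta)$ block to eliminate the corresponding controls. There remains a single constraint, $P_1-\zeta t^{N-8}y+(\text{weight}\ge R-1)=0$, which we solve for $P_1$. Tangency to this constraint is a linear equation for $\dot y$, with coefficient $\zeta t^{N-8}+O(\rho^{R-2})$. Again $u$ differs from its model value by $O(\rho^{R-2N})$.

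Passing to $q,p$ costs at most another factor $\rho^{-2N}$, which leaves errors $O(\rho^{3N})$. The weight conditions give $\dot V_j=O(\rho^{e_j-1})$, and this is the last line of (8).

Apart from powers of $\rho$, only series $1+O(\rho)$ are inverted, and $P_1$ is obtained by formal iteration. This proves the polynomial dependence. ∎

Suppose a forward orbit has $\rho>0$, bounded $(q,p)$, and $(\rho,v)\to0$. Then $\lambda$ converges to the nonzero covector $dZ$ at $o$. Read backwards, the orbit gives a $C^1$ singular curve from $o$, along which $T=\int\theta$. Our task is to find many such orbits.

## 5. Reduction to a flow and a map

Put $E=\mathcal H(q,p)$, $w=(E,v)\in\mathbb R^d$ and $c=(\rho,w)$. By (8),
$$E'=t\big(N\,p\cdot q'-(5p_1q_1+7p_2q_2)'\big)+O(t^2).\tag{9}$$
Regard $O$ as a point with $c=0$. Let $\Sigma$ be the section through $O$ on which the polar angle of $q$ is constant. Let $F$ be the return map near $O$, and let $G$ be the transition map along $\Gamma'$. Both change $c$ by $O(\rho^2)$.

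On $\{c=0\}$ they restrict to planar maps $F_0$ and $G_0$, which are independent of $A$. Choose a small box $|u|,|s|\le\delta$ whose axes are the unstable and stable curves of $F_0$. The map $G_0$ sends a point $(u_*,0)$ to a point $(0,s_*)$. By transversality, after including enough iterates of $F_0$ in $G_0$, both maps send the cone $|ds|\le|du|$ strictly into itself and expand $du$ by more than 2. For $G_0$ this holds near $(u_*,0)$.

After a linear rescaling of $c$, the maps $F$ and $G$ are as close as we wish, in any finite smoothness, to $\mathrm{id}\times F_0$ and $\mathrm{id}\times G_0$. The persistence theorem for normally hyperbolic manifolds and their strong foliations [HPS, F] therefore gives coordinates $(c,u,s)$, of any prescribed finite smoothness, in which
$$F(c,u,s)=\big(f(c)+O(|us|),\ a\,u,\ b\,s\big),\qquad a\ge2,\quad0<b\le\tfrac12 .\tag{10}$$
Here $a$ and $b$ are functions. On the centre manifold $u=s=0$, the coordinate $c$ keeps its original meaning. We write $h(c)$ for the corresponding point.

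The cone $\max(\|dc\|,|ds|)\le|du|$, with the rescaled norm, is invariant and expanded. Solve $G_u(c,u(c),0)=0$ near $u_*$, and define the *scattering map*
$$g(c)=G_c(c,u(c),0).$$
The orbit $(\lambda_j(c))_{j\in\mathbb Z}$ of the point $\lambda_0=(c,u(c),0)$ satisfies
$$\lambda_j-h(f^jc)\to0\quad(j\to-\infty),\qquad \lambda_{j+1}-h(f^jg(c))\to0\quad(j\to+\infty).\tag{11}$$
The convergence is exponential as long as the centre orbits stay near $0$. It also holds for each Taylor coefficient at $c=0$. Summing the increments of $c$ along these orbits gives $g(c)=c+O(|c|^2)$.

**Lemma 4.** *The Taylor coefficients of $f$ and $g$ at $0$ do not depend on the choice of coordinates (10). Each is a polynomial in a finite jet of $A$.*

*Proof.* By Lemma 3 and the variational equations, the Taylor coefficients of $F$ and $G$ at $O$ and along $\Gamma'$ are such polynomials. Their linear parts are independent of $A$. The equation $F\circ h=h\circ f$ then determines $h$ and $f$ by the usual recursion.

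For $g$, argue by induction on the order. The orbit equations and (11) form an inhomogeneous linear system for the coefficients of a given order of $(\lambda_j)$ and $g$. Its right side is polynomial in a finite jet of $A$, and its homogeneous part is independent of $A$.

A homogeneous solution is tangent to both the unstable and the stable curve of $F_0$, so it vanishes. The solution is therefore unique and depends linearly on the right side. ∎

System (8) has no terms linear in $\rho$. So over one return, an orbit in the centre manifold stays within $O(\rho^2)$ of $\Gamma_E$. By (8) and (9), the increments under $f$ are
$$\Delta\rho=-\tfrac12\Pi\rho^3+O(\rho^5),\qquad \Delta E=NJ(E)\rho^2+O(\rho^4),\qquad\Delta v_j=\tfrac12\Pi e_j\rho^2v_j+O(\rho^3).\tag{12}$$

The operator $f^*-1$ raises the $\rho$-order of formal series by two. Hence $\log f^*$ is a formal vector field with the leading terms (12). Write it as $-\rho^2\chi W$, normalized by $W\rho=\rho$.

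Then $\chi(0)=\pi$ and $W(0)=0$. By (5), the $w$-block of $DW(0)$ is $-\Lambda$, where
$$\Lambda=\operatorname{diag}(2N,(e_j))>0 .$$
By Borel's lemma, choose smooth $\chi$, $W$ and $g$ with these Taylor series and with $W\rho=\rho$. Let $\phi^\sigma$ be the flow of $W$.

Fix a small $\delta'>0$. A *full arc* is an arc in the box, tangent to the cone, on which $u$ ranges over $[-\delta',\delta']$. Its *label* is the value of $c$ at $u=0$.

**Lemma 5.** *Fix $K,C\ge2$, and take the coordinates (10) sufficiently smooth. Suppose a full arc has label $c=(\rho,w)$, with $\rho>0$ small and $|w|\le C\rho$. Let $\sigma\in[1/C,C]$. Then the flow (8) carries a subarc onto a full arc with label*
$$g(\phi^{-\tilde\sigma}c)+O(\rho^K),\qquad\text{where }\tilde\sigma=\sigma+O(\rho^2).$$
*On the way, $(q,p)$ stays bounded and the centre coordinates are $O(\rho)$.*

*Proof.* Each iterate of $\hat f=\exp(-\rho^2\chi W)$ moves along a $W$-orbit by a time comparable to $-\rho^2$. Choose $L\asymp\rho^{-2}$ such that $\hat f^Lc=\phi^{-\tilde\sigma}c$ with $\tilde\sigma=\sigma+O(\rho^2)$. In the region concerned, $Df=I+O(\rho^2)$, so $L$ iterates amplify errors only by a bounded factor.

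Take the subarc around $u=0$ whose first $L$ iterates have $|u|\le\delta$. At step $j$ we have $|u|\le2^{j-L}\delta$ and $|s|\le2^{-j}\delta$. Thus $|us|\le2^{-L}$ throughout, and the initial centre coordinates are $c+O(2^{-L})$.

By (10), the $L$th iterate crosses the box with $|s|\le2^{-L}$ and with centre coordinates $f^Lc+O(L2^{-L})$. Its image under $G$ contains a full arc. Since $\partial_uG_u\ne0$, the label of this arc is the image of $f^Lc$ under the scattering map, up to $O(L2^{-L})$.

Replacing $f$ and the scattering map by their smooth models costs $O(\rho^K)$. ∎

## 6. Steering to the singular point

A *word* is a finite sequence $\sigma=(\sigma_1,\dots,\sigma_r)$ of positive numbers. Put $|\sigma|=\sum\sigma_i$ and
$$B_\sigma=\phi^{\sigma_1}g^{-1}\phi^{\sigma_2}g^{-1}\cdots\phi^{\sigma_r}g^{-1}.$$

This map acts on formal curves $\gamma(\rho)=(\rho,\sum_{l\ge1}w_l\rho^l)$, regarded as graphs. The action is triangular:
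$$w_l\mapsto e^{-|\sigma|(l+\Lambda)}w_l+\text{a polynomial in }w_1,\dots,w_{l-1}.$$
So there is a unique invariant formal curve $\gamma_\sigma$. On finite jets of curves, the iterates converge to $\gamma_\sigma$ uniformly on bounded sets.

For a fixed formal curve $\gamma$, let $\operatorname{ord}(\sigma,\gamma)$ be the least $\rho$-order of a $(d+1)\times(d+1)$ minor of $\partial_\sigma B_\sigma(\gamma(\rho))$. Call $A$ *controllable* if $\operatorname{ord}(\sigma,\gamma_{\sigma'})<\infty$ for some words $\sigma,\sigma'$.

**Proposition 6.** *If $A$ is controllable, the pairs $\big(\text{endpoint},\int\theta\big)$ of singular curves from $o$ fill an open subset of $\mathbb R^n\times\mathbb R$. This subset contains a continuous curve tending to $(o,0)$. The singular curves reaching points near this curve have velocity $X_0(o)+o(1)$, uniformly as the points approach $(o,0)$.*

*Proof.* **Choice of a periodic word.** Let $\kappa$ be the minimum of $\operatorname{ord}(\sigma,\gamma_{\sigma'})$ over all pairs of words, and let $(\sigma,\sigma')$ attain it.

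For large $j$, the map $B_{\sigma'}^jB_\sigma$ sends any given small ball of $\kappa$-jets around $\gamma_{\sigma'}$ into itself. By Brouwer's theorem and uniqueness, its invariant curve $\gamma^{(j)}$ has its $\kappa$-jet in this ball. Hence $\operatorname{ord}(\sigma,\gamma^{(j)})\le\kappa$ for large $j$.

Let $\sigma^*$ be the concatenation of $\sigma$ with $j$ copies of $\sigma'$. Then $B_{\sigma'}^j\gamma_{\sigma^*}=\gamma^{(j)}$, so $\operatorname{ord}(\sigma^*,\gamma_{\sigma^*})=\kappa$.

Let $\gamma$ be a smooth representative of $\gamma_{\sigma^*}$. From now on $\sigma,\sigma'$ denote words near $\sigma^*$. Put
$$\Psi_\rho(\sigma,\sigma')=B_\sigma B_{\sigma'}\gamma(\rho).$$
The minimality of $\kappa$ gives two facts, uniformly for small $\rho$ and for $\sigma,\sigma'$ within some distance $2\eta$ of $\sigma^*$:

1. Every maximal minor of $D\Psi_\rho$ is $O(\rho^\kappa)$.
2. One fixed minor, formed from $\sigma'$-columns, has size at least a constant times $\rho^\kappa$.

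For the second fact, note that $DB_\sigma$ is invertible, the coefficients of order below $\kappa$ vanish identically, and the coefficient of order $\kappa$ is continuous. In particular,
$$\mathcal S=\{B_\sigma\gamma(\rho):0<\rho<\rho_0,\ |\sigma-\sigma^*|<\eta\}$$
is open for small $\rho_0$.

**The induction.** Take $K=\kappa+2$. Suppose a full arc has label $c=B_\sigma\gamma(\rho)\in\mathcal S$. Apply Lemma 5 once for each letter of $\sigma$. A subarc is carried onto a full arc whose label $c_1$ satisfies
$$B_{\tilde\sigma}c_1=c+O(\rho^K),\qquad\tilde\sigma=\sigma+O(\rho^2).$$
By formal invariance, $\gamma(\rho)=B_{\sigma^*}\gamma(\rho_1)+O(\rho^K)$ with $\rho_1=e^{-|\sigma^*|}\rho+O(\rho^2)$. Thus
$$B_{\tilde\sigma}c_1=\Psi_{\rho_1}(\sigma,\sigma^*)+\epsilon,\qquad\epsilon=O(\rho^K).$$

For $0\le\nu\le1$, we solve
$$\Psi_{\rho_1}\big(\sigma+\nu(\tilde\sigma-\sigma),\,\sigma'(\nu)\big)=\Psi_{\rho_1}(\sigma,\sigma^*)+\nu\epsilon,\qquad\sigma'(0)=\sigma^*,$$
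varying only the entries of $\sigma'$ selected in fact 2. Differentiating in $\nu$ gives an ordinary differential equation for $\sigma'$. By Cramer's rule and the two facts,
$$|d\sigma'/d\nu|\le C|\tilde\sigma-\sigma|+C\rho^{-\kappa}|\epsilon|=O(\rho^2).$$
So the solution exists up to $\nu=1$, with $|\sigma'(1)-\sigma^*|<\eta$. Therefore $c_1=B_{\sigma'(1)}\gamma(\rho_1)\in\mathcal S$.

We can repeat this forever, with $\rho$ decreasing geometrically. The nested compact subarcs have a common point. Its orbit has bounded $(q,p)$ and $c\to0$, so it gives a singular curve from $o$.

**Arcs in the fibres.** For $\lambda$ near $O$ in the phase space of (8), let $I_\lambda$ be a short segment through $\lambda$ in the $p_2$ direction. All its points have the same projection to $\mathbb R^n$ and the same value of $T$.

By (6) and the inclination lemma, there is a fixed $j$ such that $I_\lambda$, pushed to $\Sigma$ by the flow and iterated $j$ times, contains a full arc. Its label $\ell(\lambda)$ is continuous in $\lambda$, and $\ell(h(c))=f^j(c)$.

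The set $\{\lambda:\rho>0,\ \ell(\lambda)\in\mathcal S\}$ is therefore open. It contains the curve $\rho\mapsto h(f^{-j}B_{\sigma^*}\gamma(\rho))$. Its projection to $\mathbb R^n\times\mathbb R$ is the required open set. The statement about velocities follows from $u_i=O(t)$. ∎

## 7. One controllable example

**Proposition 7.** *The space $\mathcal A$ contains a controllable element.*

*Proof.* To each slow variable $V\ne Z$ assign a different integer $k_V\ge R+30$, with the largest assigned to $\zeta-1$. Put
$$\psi_V=t^{k_V-2}(|q|^2-1)^2,$$
and write $\psi_\zeta$ for $\psi_{\zeta-1}$. Each $\psi_V$ is a polynomial in $(t,Q_1,Q_2)$ of weight $\ge R$. Take $\theta=\psi_Tdt$, take $\Xi_i=0$ for $i\ge1$, and set
$$\Xi_0=\sum_a\psi_{z_a}\partial_{z_a}+\Big(\sum_a\psi_{\zeta_a}z_a+\sum_i(\psi_{\alpha_i}\beta_i+\psi_{\beta_i}\alpha_i)+\psi_\zeta Z\Big)\partial_Z .$$
Equations (7) give
$$\dot z_a=\psi_{z_a},\quad\dot\zeta_a=-\zeta\psi_{\zeta_a},\quad\dot\zeta=-\zeta\psi_\zeta,\quad\dot\beta_i=\psi_{\beta_i},\quad\dot\alpha_i=-\psi_{\alpha_i}+\alpha_i\psi_\zeta,\quad\dot T=\psi_T .$$
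So each of these variables satisfies
$$V'=\pm t^{k_V}(|q|^2-1)^2(1+O(\rho)).\tag{13}$$

Add to this list the variable $Z$, with $k_V=N$, and the variable $t^NE$, with $k_V=N+1$. We now have $d$ functions with distinct exponents. We claim that, in the region $v=O(\rho)$, $E=O(t)$,
$$V\circ f-V=(a_V+o(1))\,t^{k_V+1},\qquad V\circ g-V=(b_V+o(1))\,t^{k_V},\tag{14}$$
where $a_V,b_V$ are constants and $b_V\ne0$.

Consider $f$ first. Centre orbits in this region stay within $O(t)$ of $\Gamma$, so $a_V=0$ for the variables in (13). By Lemma 3 and (12), the increments of $Z$ and $t^NE$ are
$$t^N(\Pi E-J)+O(t^{N+1})\qquad\text{and}\qquad Nt^{N+1}(J-\Pi E)+O(t^{N+2}).$$
Each remainder is the indicated power of $t$ times a continuous function of $c$. Now apply (5).

For $g$, integrate along the orbit (11) over $|j|\le\rho^{-1/2}$. The truncation error is exponentially small. The two centre orbits contribute $o(t^{k_V})$, by the estimate for $f$. At each return, the orbit is within $O(\rho)$ of $\Gamma'$. Hence $b_V=\pm\int_{\Gamma'}(|q|^2-1)^2d\tau$ for the variables in (13). Lemma 3 and (9) give $b_Z=-\mathcal J$ and $b_{t^NE}=N\mathcal J$. All these numbers are nonzero by Lemma 2. This proves (14).

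Let $\gamma=\gamma_{\sigma'}$ for any word $\sigma'$. Since $WE=-2NE+O(|c|^2)$ and $Dg(0)=I$, we have $E=O(t)$ on $\gamma$ and on its images. So (14) applies there.

Take a word $\sigma$ of length $d+1$. Put $t_{d+1}=\rho^2$ and $t_{i-1}=e^{2\sigma_i}t_i$. By (12) and (14), at the point $B_\sigma\gamma(\rho)$ we have $t=t_0+o(\rho^2)$ and
$$V=V(\gamma(\rho))+a'_V\big(t_0^{k_V}-t_{d+1}^{k_V}\big)-b_V\sum_{i=1}^{d+1}t_i^{k_V}+o(\rho^{2k_V}),$$
with constants $a'_V$. These functions are smooth in $(\rho,\sigma)$. The formulas thus identify Taylor coefficients in $\rho$, and may be differentiated in $\sigma$.

Use $t_0/\rho^2,\dots,t_d/\rho^2$ as parameters. The leading coefficient of the Jacobian of $(t,(V))$ is a nonzero multiple of
$$\det\big((t_i/\rho^2)^{k_V-1}\big)_{V,\ 1\le i\le d}.$$
This is a generalized Vandermonde determinant with distinct positive nodes and distinct exponents, so it is nonzero. Since $(t,(V))$ is a polynomial function of $c$, it follows that $\operatorname{ord}(\sigma,\gamma)<\infty$. ∎

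For fixed words, Lemma 4 shows that the Taylor coefficients of $W$, $B_\sigma$ and $\gamma_{\sigma'}$ are polynomials in finite jets of $A$. Here we use that $\chi(0)$ and $\Lambda$ are independent of $A$. Taking a nonzero coefficient of the minor just found gives the following.

**Corollary 8.** *There is a nonzero polynomial $\mathsf P$ in a finite jet of $A\in\mathcal A$ such that $A$ is controllable whenever $\mathsf P(A)\ne0$.*

## 8. Proofs of Theorems A and B

Put $S=Rs_0-1$. Let $n_0=n_0(m)$ be the dimension of the free nilpotent Lie algebra of rank $m$ and step $S$.

Call a distribution *free* at $o$ if the brackets of length at most $S$ of a frame span a space of dimension $n_0$ there. For $n\ge n_0$, this is a Zariski open condition on jets. It is nonempty, as the product of the free nilpotent group with a Euclidean space shows.

The next lemma is a variant of the Rothschild–Stein approximation [RS].

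**Lemma 9.** *There are weights $d_a$, depending only on $m$ and $n$, such that every marked distribution that is free at $o$ belongs to $\mathcal A$ in suitable coordinates. Locally, these coordinates can be chosen to depend smoothly on parameters.*

*Proof.* Choose functions $x_j$ vanishing at $o$ and a frame with $X_ix_j=\delta_{ij}$, such that $X_0(o)$ spans the marked ray. Let $Y_1,\dots,Y_{n_0}$ be the brackets in a Hall basis, beginning with the $X_i$, and let $\ell_i\le S$ be their lengths. Complete them to a frame of $TM$ by fields that annihilate the $x_j$, and give these $\ell_i=S+1$.

Use the coordinates
$$\omega\mapsto e^{\omega_nY_n}\circ\cdots\circ e^{\omega_1Y_1}(o).$$
In them, $\partial^\alpha\varphi(0)=Y_1^{\alpha_1}\cdots Y_n^{\alpha_n}\varphi(o)$.

Say that $\varphi$ has *order $\ge l$* if $X_I\varphi(o)=0$ for all products $X_I$ of fewer than $l$ of the $X_i$. By the Poincaré–Birkhoff–Witt theorem, for $l\le S+1$ this means that the Taylor series of $\varphi$ contains only monomials $\omega^\alpha$ with $\sum\ell_i\alpha_i\ge l$.

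Let $\hat Y_i$ be the same brackets of the model fields, and set
$$\xi(\omega)=e^{\omega_{n_0}\hat Y_{n_0}}\circ\cdots\circ e^{\omega_1\hat Y_1}(0)\in\hat M.$$
The base coordinates of $\xi$ are the $x_j$. By the same theorem, $X_I(\varphi\circ\xi)(o)=\hat X_I\varphi(0)$ for $|I|\le S$ and every function $\varphi$ on $\hat M$. Hence
$$X_i(\varphi\circ\xi)-(\hat X_i\varphi)\circ\xi\ \text{ has order }\ge S,\qquad X_i\omega_a\ \text{ has order }\ge\ell_a-1.\tag{15}$$

The model has step $s_0$, so $\xi$ is already a submersion in the variables with $\ell_i\le s_0$. Replace $\dim\hat M$ of these variables by $\xi$. Call the remaining variables $z_a$, and give them the weights $d_a=\lceil\ell_a/s_0\rceil\le R$.

Every $\omega_i$ has weight at least $\ell_i/s_0$ in the new coordinates. So order $\ge l$ implies weight $\ge\lceil l/s_0\rceil$. Since $\lceil S/s_0\rceil=R$ and $\lceil(\ell_a-1)/s_0\rceil\ge d_a-1$, (15) gives the conditions defining $\mathcal A$. ∎

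Choose $l\ge S$ so large that $\mathsf P$ depends only on $l$-jets. Let $\mathcal M_l$ be the manifold of $l$-jets of marked distributions. Let $\mathcal A_l$ be the space of $l$-jets of elements of $\mathcal A$, and let $\mathcal D$ be the group of $(l+1)$-jets of coordinate changes. Since $l\ge R$, a germ whose $l$-jet lies in $\mathcal A_l$ belongs to $\mathcal A$.

By Lemma 9, the action map $\mathcal D\times\mathcal A_l\to\mathcal M_l$ has a smooth local right inverse at every free jet. It is therefore a submersion, and so an open map, near a preimage of that jet. The set $\{\mathsf P\ne0\}$ is open and dense in $\mathcal A_l$, and free jets are dense in $\mathcal M_l$.

Consequently, the image of $\mathcal D\times\{\mathsf P\ne0\}$ has dense interior. This interior $\mathcal G$ is coordinate-invariant, and Proposition 6 applies to every germ whose jet lies in $\mathcal G$.

**Proof of Theorem A.** Forgetting the marking is an open surjective map on jets. So it sends $\mathcal G$ to an open dense set of jets of distributions. The distributions whose jet at $o$ lies in this set form an open dense set. For each of them, projecting the open set of Proposition 6 to $M$ gives a nonempty open subset of $\mathrm{Abn}(o)$. ∎

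**Proof of Theorem B.** To a tuple that is independent at $o$, attach the distribution $\operatorname{span}(f_i)$, the ray $\mathbb R_+f_0(o)$, and the form with $\theta(f_0)=1$ and $\theta(f_i)=0$ for $i\ge1$. This is a continuous open map on jets. Hence the resulting jet lies in $\mathcal G$ for an open dense set of tuples.

The singular curves of Proposition 6 have velocity close to a fixed positive multiple of $f_0(o)$. Reparametrized by $\int\theta$, they become trajectories of the control-affine system, with small bounded controls and duration $T=\int\theta$. Their lifts to $\Delta^\perp\setminus 0$ solve the adjoint equation and annihilate every $f_i$. So these controls are singular.

Along the continuous curve in Proposition 6, $T$ is positive and tends to $0$. It therefore takes every small positive value. The corresponding slice of the open set is a nonempty open set of critical values at time $T$. ∎

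## References

[AGL] A. Agrachev, A. Gentile, A. Lerario, *Geodesics and horizontal-path spaces in Carnot groups*, Geom. Topol. 19 (2015).

[BD] C. Bonatti, L. Díaz, *Persistent nonhyperbolic transitive diffeomorphisms*, Ann. of Math. 143 (1996).

[BFPR] A. Belotto da Silva, A. Figalli, A. Parusiński, L. Rifford, *Strong Sard conjecture and regularity of singular minimizing geodesics for analytic sub-Riemannian structures in dimension 3*, Invent. Math. 229 (2022).

[BPR] A. Belotto da Silva, A. Parusiński, L. Rifford, *Abnormal singular foliations and the Sard conjecture for generic co-rank one distributions*, Rev. Mat. Iberoam. 41 (2025).

[BV] F. Boarotto, D. Vittone, *A dynamical approach to the Sard problem in Carnot groups*, J. Differential Equations 269 (2020).

[CJT1] Y. Chitour, F. Jean, E. Trélat, *Genericity results for singular curves*, J. Differential Geom. 73 (2006).

[CJT2] Y. Chitour, F. Jean, E. Trélat, *Singular trajectories of control-affine systems*, SIAM J. Control Optim. 47 (2008).

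[F] N. Fenichel, *Asymptotic stability with rate conditions II*, Indiana Univ. Math. J. 26 (1977).

[GH] J. Guckenheimer, P. Holmes, *Nonlinear Oscillations, Dynamical Systems, and Bifurcations of Vector Fields*, Springer, 1983.

[GLS] M. Gidea, R. de la Llave, T. Seara, *A general mechanism of diffusion in Hamiltonian systems: qualitative results*, arXiv:1405.0866.

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[K1] I. Kupka, *Counterexample to the Morse–Sard theorem in the case of infinite-dimensional manifolds*, Proc. Amer. Math. Soc. 16 (1965).

[K2] I. Kupka, *The ubiquity of Fuller's phenomenon*, in Nonlinear Controllability and Optimal Control, Dekker, 1990.

[LLNPR] E. Le Donne, A. Lerario, L. Nalon, N. Paddeu, L. Rizzi, *Sard property for rank 2 polarizations in metabelian Lie groups*, arXiv:2607.12530.

[LMOPV] E. Le Donne, R. Montgomery, A. Ottazzi, P. Pansu, D. Vittone, *Sard property for the endpoint map on some Carnot groups*, Ann. Inst. H. Poincaré Anal. Non Linéaire 33 (2016).

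[LRT] A. Lerario, L. Rizzi, D. Tiberio, *A sub-Riemannian endpoint map with no regular values*, arXiv:2609.05991.

[M] R. Montgomery, *A Tour of Subriemannian Geometries, Their Geodesics and Applications*, AMS, 2002.

[RS] L. Rothschild, E. Stein, *Hypoelliptic differential operators and nilpotent groups*, Acta Math. 137 (1976).

[WZ] B. Wang, I. Zelenko, *An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps*, arXiv:2610.24080.

[ZLH] M. Zelikin, L. Lokutsievskii, R. Hildebrand, *Typicality of chaotic fractal behavior of integral vortices in Hamiltonian systems with discontinuous right hand side*, J. Math. Sci. 221 (2017).
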